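\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Assumption}{Assumption}
\renewcommand{\theAssumption}{\Alph{Assumption}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
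\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}

\title{Stationary solutions of the undamped\\ stochastic heat equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the stochastic heat equation on the real line, with space--time white noise, a Lipschitz coefficient $\si$ and neither drift nor damping, has a stationary solution. The kernel of this Volterra equation is not square-integrable at infinity, so the known criteria do not apply. If $|\si(y)|$ is of order $(1+|y|)^\ga$, we prove that a stationary solution with a finite local moment of some positive order exists if and only if $\ga>3/4$, whatever the size of the noise. This solution is unique, is a function of the noise, and attracts every bounded initial condition. Its moments are finite below the order $4\ga-3$ and infinite above it. If $\si$ has a zero, the only stationary solutions in the same class are constants.
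\end{abstract}

\section{Introduction}

The subject of this paper is the long-time behaviour of the stochastic Volterra equation
\begin{equation}\label{SHE}
Y(t,x)=\int_\R p_{t-s}(x-y)Y(s,y)\,\dd y+\int_s^t\int_\R p_{t-r}(x-y)\si(Y(r,y))\,W(\dd r,\dd y),
\end{equation}
which is to hold for $x\in\R$ and all $s<t$ in a time interval $I$. Here $p$ is the heat kernel, $\si$ is a Lipschitz function and $W$ is Gaussian white noise. In other words, $Y$ is a mild solution of $\partial_tY=\frac12\partial_x^2Y+\si(Y)\dot W$ in the sense of \cite{Walsh}. We ask for which $\si$ the equation has a stationary solution, and which moments stay bounded as $t\to\infty$.

For Volterra equations in space and time driven by L\'evy bases, these two questions were taken up by Chong \cite{Chong}. He constructs stationary solutions when the kernel, the noise and the Lipschitz constant satisfy a size condition. He also proves that moments stay bounded if the kernel is suitably integrable and $\si$ grows sublinearly. In one space dimension both results need a damping term, because $\int_0^\infty\int_\R p_t(x)^2\,\dd x\,\dd t=\infty$. For this reason, instability of the undamped equation is predicted in \cite[Sect.~5]{Chong}.

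Other work on invariant measures in unbounded domains mostly follows one of two routes. Either the equation has a dissipative drift, as in \cite{AM}, or the dimension is at least three and the noise is weak and spatially correlated \cite{DS,TZ,GL,CE}. For the analogous lattice systems in low dimensions, with a coefficient that has zeros, one finds clustering instead of non-trivial equilibria \cite{Shiga92,CG}. The result closest to ours is due to Dunlap and Mukherjee \cite{DM}. They consider the \emph{linear} heat equation forced by a multiplicative and an independent additive noise, and obtain stationary solutions, which have Cauchy marginals under strong disorder. For white noise on the line, that model corresponds to $\si(y)=(a^2+b^2y^2)^{1/2}$. We are not aware of an earlier existence result for \eqref{SHE} with a general non-vanishing coefficient, or with any non-vanishing coefficient of sublinear growth.

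We show that the answer is decided by the growth of $\si$, and that fast growth \emph{stabilizes} the equation. If $|\si(y)|$ is of order $(1+|y|)^\ga$, then, among solutions with a bounded local moment of some positive order,
\[ \text{a stationary solution exists}\quad\Longleftrightarrow\quad \ga>\tfrac34, \]
and its tail index is $4\ga-3$. No size condition enters. The predicted instability is therefore real for moments of order one and higher, but may fail for small orders.

The number $3/4$ is also the critical H\"older exponent for pathwise uniqueness in \eqref{SHE}; see \cite{MP,MMP} and, for the endpoint, \cite{LXY}. That problem concerns small values and short times. Ours concerns large values and long times, and the proofs use none of those results. We do borrow from \cite{MMP} the picture of rare positive and negative clusters that fail to annihilate each other. The device of applying a concave function to a local mass is taken from extinction proofs such as those in \cite{MT,KKMS}.

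Section~\ref{prelim} fixes the notation and lists the known results that we use. Section~\ref{exist} contains the existence theorem and a rigidity theorem valid for every Lipschitz coefficient. The converse to the existence theorem is stated in Section~\ref{inst}. Section~\ref{lemmata} collects the auxiliary results, and the theorems are proved in Section~\ref{proofs}.

\section{Preliminaries}\label{prelim}

The following notation is used throughout.
\begin{center}
\begin{tabular}{p{1.8cm}p{12.6cm}}
$I$ & either $\R_+=[0,\infty)$ or $\R$;\\
$(\F_t)$ & a filtration satisfying the usual hypotheses, relative to which $W$ is a white noise;\\
$\E_s$, $\P_s$ & conditional expectation and probability given $\F_s$;\\
$p_t$, $P_t$ & the kernel $(2\pi t)^{-1/2}\ee^{-x^2/(2t)}$, and convolution with it;\\
$\cE$ & the measurable $f$ with $\int_\R \ee^{-a|x|}|f(x)|\,\dd x<\infty$ for all $a>0$, topologized by these norms;\\
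$\phi_L$ & the probability density $(2L)^{-1}\ee^{-|x|/L}$;\\
$\av{h}{D}$ & the average of a function $h$ over a set $D\subseteq\R^2$;\\
$c$, $C$ & strictly positive finite constants that may change from line to line.
\end{tabular}
\end{center}
The weights $\phi_L$ satisfy
\begin{equation}\label{phi}
\begin{gathered}
\phi_L''=L^{-2}(\phi_L-\delta_0),\qquad P_t\phi_L\le \ee^{t/(2L^2)}\phi_L,\qquad \phi_L(x+y)\le \ee^{|y|/L}\phi_L(x),\\
p_t+L|p_t'|\le C\phi_L\quad\text{for } L^2\le t\le 9L^2.
\end{gathered}
\end{equation}
The coefficient $\si$ is always globally Lipschitz. We rely on three known facts.
\begin{enumerate}
\item[(F1)] For an $\F_s$-measurable $f\in\cE$, Equation~\eqref{SHE} with $Y(s)=f$ has a unique random field solution with finite conditional second moments, which we denote by $S_{s,t}f$. It is continuous on $(s,\infty)\times\R$, takes values in $\cE$, has finite conditional moments of all orders, and satisfies $S_{r,t}S_{s,r}f=S_{s,t}f$ a.s. See \cite{CD15,CD14,CH}.
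\item[(F2)] If $f\le f'$, then $S_{s,t}f\le S_{s,t}f'$ a.s.\ \cite{Mueller,Shiga94,CH}. For continuous initial data of subexponential growth, the same is true if Lipschitz drifts $b(Y)$ and $b'(Y)$ with $b\le b'$ are added to the two equations \cite{Shiga94}.
\item[(F3)] A continuous martingale $N$ on $[s,t]$ satisfies $\P_s([N]_t^{1/2}>z)\le C\,\E_s|N_t|/z$ with a universal constant \cite{Burk}.
\end{enumerate}

\begin{Definition}\label{def}
A \emph{solution} on $I$ is a predictable $\cE$-valued process $Y$ with $Y(t)=S_{s,t}Y(s)$ a.s.\ for all $s<t$ in $I$. A solution on $\R$ is \emph{stationary} if its law is invariant under space--time shifts. For $\theta>0$, we write $Y\in\B^\theta$ if
\[ \sup_{(t,x)\in I\times\R}\E\bigg[\bigg(\int_x^{x+1}|Y(t,y)|\,\dd y\bigg)^\theta\bigg]<\infty, \]
and we call $Y$ \emph{stable} if $Y\in\B^\theta$ for some $\theta>0$.
\end{Definition}

After time $s$, the joint law of $Y$ and $W$ is determined by the law of $Y(s)$. Hence a stationary solution is jointly stationary with $W$. A random field is called \emph{covariant} if it is a functional of $W$ that is adapted and commutes with space--time shifts.

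\section{Existence and uniqueness results on $I=\R$}\label{exist}

That noise alone can produce an equilibrium is already visible in the absence of space.

\begin{Example}\label{sde}
Let $\dd Y=\si(Y)\,\dd B$, where $B$ is a Brownian motion and $|\si(y)|$ is of order $(1+|y|)^\ga$. This diffusion has the invariant measure $\si(y)^{-2}\,\dd y$, which is finite if and only if $\ga>1/2$. There is no restoring force. The process is a time-changed Brownian motion whose large excursions are so fast that they occupy little time. When $\ga\le1$, the equilibrium has no first moment, so an $L^p$-theory with $p\ge1$ cannot detect it.
\end{Example}

For \eqref{SHE}, a large excursion occupies space as well as time, and faster growth is needed.

\begin{Assumption}\label{A}
There is $\ga\in(3/4,1)$ such that $|\si(y)|\ge c(1+|y|)^\ga$ for all $y\in\R$.
\end{Assumption}

\begin{Theorem}\label{main1}
Suppose that Assumption~\ref{A} holds.
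\begin{enumerate}
\item[(1)] Equation~\eqref{SHE} has a covariant stationary solution $Y$. It belongs to $\B^p$ for all $p\in(0,4\ga-3)$, and
\[ \P(|Y(t,x)|>z)\le Cz^{-(4\ga-3)},\qquad z\ge1. \]
\item[(2)] Every stable stationary solution coincides with $Y$.
\item[(3)] For every bounded measurable $f$, the solution $(S_{0,t}f)_{t\ge0}$ belongs to $\B^p$ for all $p\in(0,4\ga-3)$, and
\[ \lim_{t\to\infty}\sup_{x\in\R}\P\big(|S_{0,t}f(x)-Y(t,x)|>\delta\big)=0\quad\text{for all }\delta>0. \]
\end{enumerate}
\end{Theorem}

Uniqueness comes from a result that needs no growth condition.

\begin{Theorem}\label{main2}
Let $\si$ be any Lipschitz function. If $Y$ and $Y'$ are jointly stationary stable solutions, then a.s.\ $Y-Y'$ is constant in space and time, and $\si(Y)\equiv\si(Y')$. In particular, if $\si$ has a zero, then every stable stationary solution is a constant, possibly random, with values in $\si^{-1}(0)$.
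\end{Theorem}

\begin{Remark}
The exponent $4\ga-3$ has the following heuristic explanation, which is not used in the proofs. By scaling, a peak of height $z$ has width $z^{2-2\ga}$, lifetime $z^{4-4\ga}$ and mass $z^{3-2\ga}$. Small peaks are born at a rate of order one. Their masses are martingales, so they reach height $z$ with probability of order $z^{-(3-2\ga)}$. The fraction of space--time covered by peaks of height $z$ is thus $z^{6-6\ga}z^{-(3-2\ga)}=z^{3-4\ga}$.
\end{Remark}

\section{Asymptotic instability}\label{inst}

The converse to Theorem~\ref{main1} holds for all initial conditions and does not involve stationarity.

\begin{Assumption}\label{B}
There is $\ga\in[0,1]$ such that $c\le|\si(y)|\le C(1+|y|)^\ga$ for all $y\in\R$.
\end{Assumption}

\begin{Theorem}\label{main3}
Suppose that Assumption~\ref{B} holds and that \eqref{SHE} has a stable solution $Y$ on $\R_+$. Then $\ga>3/4$, and
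\[ \sup_{t\ge1,\,x\in\R}\E|Y(t,x)|^p=\infty\quad\text{for all } p>4\ga-3. \]
\end{Theorem}

Combining this with Theorem~\ref{main1}, which for $\ga=1$ is applied with every exponent in $(3/4,1)$, we obtain the announced classification.

\begin{Corollary}\label{cor}
Let $c(1+|y|)^\ga\le|\si(y)|\le C(1+|y|)^\ga$ with $\ga\in[0,1]$. A stable stationary solution exists if and only if $\ga>3/4$. In that case it is unique and attracts all bounded initial conditions, and $\E|Y(t,x)|^p$ is finite for $0<p<4\ga-3$ and infinite for $p>4\ga-3$.
\end{Corollary}

\begin{Example}
The corollary applies to $\si(y)=\beta(1+y^2)^{\ga/2}$ for every $\beta\ne0$, and neither the threshold nor the tail index depends on $\beta$. For $\ga=1$ the tail index is $1$, in agreement with the Cauchy law of \cite{DM}. For $\ga=3/4$ there is no stable solution at all.
\end{Example}

\begin{Remark}
Three questions are left open. We do not exclude stationary solutions without any local moment of positive order. We do not decide whether the moment of order exactly $4\ga-3$ is infinite when $\ga<1$. Finally, among the L\'evy bases of \cite{Chong} we treat only the Gaussian one. With jumps, the known comparison principle requires a monotone coefficient \cite{CK}, which Assumption~\ref{A} rules out.
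\end{Remark}

\section{A series of lemmata}\label{lemmata}

We first record the $L^1$-contraction property and its consequences for the solution started from zero. Put
\[ v(t):=\E|(S_{0,t}0)(x)|,\qquad V(T):=1\vee\sup_{t\le T}v(t). \]
By translation invariance, $v$ does not depend on $x$.

\begin{Lemma}\label{L1}
Let $f,f'\in\cE$ be $\F_s$-measurable and $t>s$.
\begin{enumerate}
\item[(1)] $\E_s[(S_{s,t}f-S_{s,t}f')^+]\le P_{t-s}(f-f')^+$. Consequently,
\[ \E_s|S_{s,t}f-S_{s,t}f'|\le P_{t-s}|f-f'|,\qquad \E_s|S_{s,t}f|\le P_{t-s}|f|+V(t-s). \]
\item[(2)] $V$ is subadditive. In particular, $V(T)\le C(1+T)$.
\item[(3)] If $\inf|\si|>0$, then $v(t)\ge ct^{1/4}$, and $T^{-1}\int_0^Tv(t)\,\dd t\ge V(T)/8$ for large $T$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By (F2), $(S_{s,t}f-S_{s,t}f')^+\le S_{s,t}(f\vee f')-S_{s,t}f'$. The conditional mean of the right-hand side is $P_{t-s}(f-f')^+$, which gives (1). Applying (1) to $S_{r,t+r}(S_{0,r}0)$ and $S_{r,t+r}0$, we get
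\begin{equation}\label{vsub} |v(t+r)-v(t)|\le v(r), \end{equation}
and (2) follows. In (3), $(S_{0,t}0)(0)$ is the terminal value of a martingale whose quadratic variation is at least $c\int_0^tr^{-1/2}\,\dd r$. So (F3) yields $v(t)\ge ct^{1/4}$. For $t\le T/2$, averaging \eqref{vsub} over $r\in[0,T/2]$ gives $v(t)\le 4T^{-1}\int_0^Tv$. It remains to use $V(T)\le2V(T/2)$.
\end{proof}

The next lemma constructs stationary super- and subsolutions. It is the core of the existence proof.

\begin{Lemma}\label{barrier}
Suppose that Assumption~\ref{A} holds, and let $K\in\R$ and $\theta:=4\ga-3$. For all large $a$ there are covariant fields $\un Y\le Z\le\ov Y$, depending on $a$ and $K$, with the following properties.
\begin{enumerate}
\item[(1)] $\E|Z(t,x)-K|\to0$ as $a\to\infty$.
\item[(2)] $S_{s,t}\ov Y(s)\le\ov Y(t)$ and $S_{s,t}\un Y(s)\ge\un Y(t)$ for $s<t$.
\item[(3)] For $X=\ov Y$ and $X=\un Y$, we have $\P\big(|X(t,x)|+\int_x^{x+1}|X(t,y)|\,\dd y>z\big)\le Cz^{-\theta}$ for $z\ge1$.
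\end{enumerate}
\end{Lemma}

\begin{proof}
a) We begin with the construction. The square of $\ee^{-at}p_t(x)$ has integral $(8a)^{-1/2}$ over $\R_+\times\R$. So for large $a$, Picard iteration as in \cite[Sect.~4]{Chong} gives a covariant solution of
\[ Z(t,x)=K+\int_{-\infty}^t\int_\R\ee^{-a(t-r)}p_{t-r}(x-y)\si(Z(r,y))\,W(\dd r,\dd y), \]
with $\E(Z-K)^2\le C(1+K^2)a^{-1/2}$. This proves (1). For large $a$ the iteration also converges in $L^8$, so by Kolmogorov's criterion $Z$ is continuous and of polynomial growth. It solves the heat equation with the additional drift $a(K-Z)$.

Let $U^s$ solve the equation with drift $a(K-U)^+$, started from $Z(s)$ at time $s$. By (F2), $U^s\ge Z$, and hence $U^s$ increases as $s$ decreases. Define $\ov Y:=\lim_{s\to-\infty}U^s$. The field $\un Y$ is obtained in the same way from the drift $-a(U-K)^+$. By the symmetry $y\mapsto-y$, it suffices to study $\ov Y$.

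Put $w:=U^0-Z\ge0$. This field is stationary in space and satisfies
\[ \partial_tw=\tfrac12\partial_x^2w+b+H\dot W,\qquad w(0)=0, \]
where $b=a(K-U^0)^++a(Z-K)$ and $H=\si(U^0)-\si(Z)$. From $U^0\ge Z$ and Assumption~\ref{A} we obtain
\begin{equation}\label{bH}
b\le a(Z-K)^+,\qquad H^2\ge\tfrac12\si(U^0)^2-\si(Z)^2\ge cw^{2\ga}-C(1+Z^2).
\end{equation}
In particular, $\E w(t,x)\le Ct$.

b) We now estimate $w$ on one scale at a time. Let $A\ge1$ be a constant to be chosen, and set for $k\ge0$
\[ \rho:=2^{2-2\ga},\qquad L_k:=A\rho^k,\qquad m_k(t,x):=(\phi_{L_k}\ast w(t))(x). \]
Fix $T>0$. Let $\bar\P$ and $\bar\E$ include an average over $t\in[0,T]$, and let $x=0$ unless stated otherwise. Define
\[ q_k:=\bar\P(m_k>2^k,\ m_{k+1}\le2^{k+1}),\qquad \mu_k:=\bar\E[m_k\wedge(3\cdot 2^k)]. \]
Until $A$ is fixed, all constants are independent of $A$, $k$ and $T$. We claim that
\begin{equation}\label{qk} q_k\le CA^{-1}2^{-k}\mu_k+CA\,2^{-k\theta}. \end{equation}

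Write $L=L_k$ and $\la=2^k$. We have
\begin{equation}\label{phiratio} \phi_L(x)=\rho\,\ee^{-(1-1/\rho)|x|/L}\phi_{L_{k+1}}(x). \end{equation}
So on the event that defines $q_k$, we have $m_k\le2\rho\la$. Moreover, for a constant $R$ depending only on $\ga$, the region $|x|>RL$ contributes at most $\la/2$ to $m_k$. Hence $\int_{-RL}^{RL}w\ge\la L$ on this event, and Jensen's inequality gives
\begin{equation}\label{jensen} \int_\R\phi_L^2\,w^{2\ga}\,\dd x\ge c\la^{2\ga}/L. \end{equation}
Test the equation for $w$ against $\phi_L$, which is justified by mollifying $\phi_L$. By \eqref{phi} and $w\ge0$, the process $m_k$ is a continuous semimartingale with drift at most $m_k/(2L^2)+\int\phi_Lb$. Its quadratic variation grows at rate $\int\phi_L^2H^2$. Apply It\^o's formula to $1-\ee^{-m_k/\la}$, which starts at $0$ and stays non-negative. Using \eqref{bH}, we get
\[ 0\le\frac{\bar\E[m_k\ee^{-m_k/\la}]}{2\la L^2}+\frac C\la+\frac{C}{\la^2L}-\frac{c}{\la^2}\,\bar\E\bigg[\ee^{-m_k/\la}\int_\R\phi_L^2\,w^{2\ga}\,\dd x\bigg]. \]
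By \eqref{jensen}, the last expectation is at least $cq_k\la^{2\ga}/L$. Since $m\ee^{-m/\la}\le m\wedge\la$, it follows that
\[ q_k\le C\big(\la^{1-2\ga}\mu_k/L+L\la^{1-2\ga}+\la^{-2\ga}\big). \]
This gives \eqref{qk}, because $L=A\la^{2-2\ga}$.

c) Next we link the scales. Put $B:=\sup_k2^{k\theta}q_k$. This is finite, because $\bar\P(m_k>2^k)\le CT2^{-k}$ and $\theta<1$. For the same reason, $m_k>2^k$ holds $\bar\P$-a.s.\ for only finitely many $k$. On $\{m_k>2^k\}$, let $i\ge k$ be the last such index. Then the event defining $q_i$ occurs, and $m_k\le(2\rho)^{i+1-k}2^k$ by \eqref{phiratio}. Therefore,
\begin{equation}\label{logm}
\bar\E\big[(1+\log(2^{-k}m_k))\one_{\{m_k>2^k\}}\big]\le C\sum_{i\ge k}(i+1-k)q_i\le CB2^{-k\theta}.
\end{equation}
Taking Fourier transforms shows that $m_{k+1}=\psi\ast m_k$, where $\psi$ is the probability measure $\rho^{-2}\delta_0+(1-\rho^{-2})\phi_{L_{k+1}}$. Split $m_k$ into $m_k\wedge(3\cdot2^k)$ and the excess $(m_k-3\cdot2^k)^+$. The interval $[jL_k,(j+1)L_k)$ has $\psi$-measure at most $C\ee^{-|j|/\rho}$. By \eqref{phi}, the excess on this interval is at most $3m_k(t,jL_k)\one_{\{m_k(t,jL_k)>2^k\}}$. Using stationarity in space and then \eqref{logm}, we obtain
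\[ \mu_{k+1}\le\mu_k+\sum_{j\in\mathbb Z}\bar\E\Big[\big((C\ee^{-|j|/\rho}m_k)\wedge(6\cdot2^k)\big)\one_{\{m_k>2^k\}}\Big]\le\mu_k+CB2^{k(1-\theta)}. \]
Thus $\mu_k\le3+CB2^{k(1-\theta)}$, and \eqref{qk} becomes $B\le CA^{-1}(1+B)+CA$. Now fix $A$ so large that $CA^{-1}\le1/2$. Then $B$ is bounded uniformly in $T$, and so is $2^{-k(1-\theta)}\mu_k$.

d) The field $m_k$ is an average of translates of $w$, and also of translates of $m_0$. By concavity and stationarity in space, $\bar\E[w\wedge2^k]$ and $\bar\E[m_0\wedge2^k]$ are both at most $\mu_k\le C2^{k(1-\theta)}$. Since $w(t)$ has the law of $U^{-t}(0)-Z(0)$, which increases in $t$, we may let $T\to\infty$. The same two bounds then hold for $\ov Y-Z$, and (3) follows from Markov's inequality. In particular, $\ov Y(s)\in\cE$ a.s.

Finally, (F2) gives $S_{s,t}U^{r}(s)\le U^{r}(t)$ for $r<s<t$. As $r\to-\infty$, $U^r(s)$ tends to $\ov Y(s)$ in $\cE$, and (2) follows from Lemma~\ref{L1}(1).
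\end{proof}

The next two lemmata apply both to solutions and to differences of solutions. We say that a predictable $\cE$-valued process $X$ on $\R_+$ is \emph{controlled} by $(H,\Gamma)$ if, for all $0\le s<t$,
\begin{align}
X(t,x)&=P_{t-s}X(s)(x)+\int_s^t\int_\R p_{t-r}(x-\xi)H(r,\xi)\,W(\dd r,\dd\xi),\label{c1}\\
\E_s|X(t,x)|&\le P_{t-s}|X(s)|(x)+\Gamma(t-s).\label{c2}
\end{align}
Here the stochastic integral is required to be square-integrable given $\F_s$, and $\Gamma$ is a deterministic non-decreasing function with $1\le\Gamma(T)\le C(1+T)$. By Lemma~\ref{L1}, a solution $Y$ is controlled by $(\si(Y),V)$, and a difference $Y-Y'$ by $(\si(Y)-\si(Y'),1)$. For a time scale $T\ge1$, we write
\begin{gather*}
L:=\sqrt T,\qquad D(s,x):=[s,s+T]\times[x-L,x+L],\\
\Theta_t(x):=(\phi_L\ast|X(t)|)(x),\qquad\ov\Theta_s(x):=\frac1T\int_s^{s+T}\Theta_t(x)\,\dd t.
\end{gather*}
Note that $\av{|X|}{D(s,x)}\le\ee\,\ov\Theta_s(x)$.

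\begin{Lemma}\label{energy}
Let $X$ be controlled by $(H,\Gamma)$. Fix $s\ge0$ and $x\in\R$, and put $\Xi:=\Theta_s(x)+\Gamma(9T)$. The following holds for all $z>0$.
\begin{enumerate}
\item[(1)] The variable $Q:=\int_s^{s+3T}\int_\R\ee^{-(\xi-x)^2/(6T)}H(r,\xi)^2\,\dd\xi\,\dd r$ satisfies $\P_s(Q>z^2T\,\Xi^2)\le C/z$.
\item[(2)] Let $h\le3T$, let $D\subseteq[s,s+3T]\times[x-L,x+L]$ be a Borel set, and let $\tau$ be a deterministic Borel function on $D$ with $s\vee(t-h)\le\tau(t,y)\le t$. Then the field
\[ M(t,y):=\int_{\tau(t,y)}^t\int_\R p_{t-r}(y-\xi)H(r,\xi)\,W(\dd r,\dd\xi) \]
satisfies $\P_s\big(\iint_DM^2>z^2\sqrt h\,T\,\Xi^2\big)\le C/z$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{c1}, $X(s+9T,x)$ is the terminal value of a martingale with quadratic variation $\int_s^{s+9T}\int p_{s+9T-r}(x-\xi)^2H^2\ge cQ/T$. By \eqref{c2} and \eqref{phi}, $\E_s|X(s+9T,x)|\le C\Xi$. So (1) follows from (F3).

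For (2) we use Lenglart's stopping argument \cite{Lenglart}. Since $p_u^2=(4\pi u)^{-1/2}p_{u/2}$, the Gaussian tail bound gives
\[ k(r,\xi):=\iint_D\one_{\{\tau(t,y)\le r\le t\}}\,p_{t-r}(y-\xi)^2\,\dd t\,\dd y\le C\sqrt h\,\ee^{-(\xi-x)^2/(6T)}. \]
So the continuous increasing process $A_u:=\int_s^u\int kH^2$ satisfies $A_\infty\le C\sqrt h\,Q$. Stop all stochastic integrals when $A$ reaches the level $b:=z^2\sqrt h\,T\,\Xi^2$. The It\^o isometry and Markov's inequality yield
\[ \P_s\Big(\iint_DM^2>b\Big)\le\P_s(A_\infty\ge b)+b^{-1}\E_s[A_\infty\wedge b]. \]
By (1), both terms are at most $C/z$.
\end{proof}

We will repeatedly select a good time by the following consequence of Markov's inequality in the time variable. If $\P(\ov\Theta_s(x)>\ell)\le q$ and $\delta>0$, then
\begin{equation}\label{select}
\P(\Theta_t(x)>T^\delta\ell)\le q+T^{-\delta}\quad\text{for some deterministic } t\in[s,s+T].
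\end{equation}
The next lemma says that the large-scale averages of a stable field are typically much smaller than $\Gamma$, up to an arbitrarily small power of $T$.

\begin{Lemma}\label{dilute}
Let $X$ be controlled by $(H,\Gamma)$ and belong to $\B^\theta$, where $\theta\in(0,1)$. Put $\epsilon:=\theta/4$. Then
\begin{equation}\label{pointwise} \sup_{t\ge1,\,x\in\R}\E|X(t,x)|^\theta<\infty. \end{equation}
Furthermore, for every $\eta>0$ there are $\kappa>0$ and $J\ge1$ such that for all large $T$,
\begin{equation}\label{dil}
\sup_{s\ge JT,\,x\in\R}\P\big(\ov\Theta_s(x)>T^\eta\,\Gamma(9T)^{1-\epsilon}\big)\le T^{-\kappa}.
\end{equation}
\end{Lemma}

\begin{proof}
The function $z\mapsto z^\theta$ is concave and subadditive. So \eqref{c2}, applied over one time unit, gives \eqref{pointwise}. Subadditivity also gives $\E\Theta_s(x)^\theta\le CL$, and then \eqref{c2} and \eqref{phi} yield
\begin{equation}\label{apriori} \E\,\ov\Theta_s(x)^\theta\le CT. \end{equation}
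Call $\eta$ \emph{admissible} if \eqref{dil} holds for some $\kappa$ and $J$. By \eqref{apriori}, $2/\theta$ is admissible. It suffices to show that if $\beta$ is admissible, then so is $(1-\epsilon)\beta+4\delta$ for every $\delta>0$. Below, an event is \emph{likely} if its complement has probability at most a negative power of $T$, uniformly in $s$ and $x$.

Let $J$ belong to $\beta$. Put $\ell:=T^\beta\Gamma(9T)\ge1$ and $D:=D(s,x)$, where $s\ge(J+2)T$. By \eqref{select}, there is $s'\in[s-2T,s-T]$ such that $\Theta_{s'}(x)\le T^\delta\ell$ is likely. Write $X$ on $D$ by means of \eqref{c1}, starting at time $s'$. The first term is bounded by $C\Theta_{s'}(x)$. To the second we apply Lemma~\ref{energy}(2) with $\tau\equiv s'$, $h=3T$ and $z=T^{\delta/2}$. It follows that $\av{X^2}{D}^{1/2}\le T^{2\delta}\ell$ is likely.

By \eqref{pointwise}, it is also likely that $|X|>\ell^{1-\epsilon}$ holds on at most a fraction $T^\delta\ell^{-\theta(1-\epsilon)}$ of $D$. On the intersection of these two events, the Cauchy--Schwarz inequality and $\theta(1-\epsilon)/2\ge\epsilon$ give
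\begin{equation}\label{onebox}
\av{|X|}{D}\le\ell^{1-\epsilon}+T^{2\delta}\ell\,\big(T^\delta\ell^{-\theta(1-\epsilon)}\big)^{1/2}\le2T^{3\delta}\ell^{1-\epsilon}.
\end{equation}
Finally, $\ov\Theta_s(x)\le C\sum_{j\in\mathbb Z}\ee^{-|j|}\av{|X|}{D(s,x+jL)}$. It is likely that \eqref{onebox} holds for all boxes with $|j|\le\log^2T$. By \eqref{apriori}, it is likely that the remaining terms sum to at most $1$. Hence $\ov\Theta_s(x)\le T^{4\delta}\ell^{1-\epsilon}$ is likely, as required.
\end{proof}

The last lemma shows that the range of dependence is essentially diffusive.

\begin{Lemma}\label{local}
Suppose that Assumption~\ref{B} holds with $\ga<1$, and put $\la(T):=T^{1/(4(1-\ga))}$. Let $u(t):=S_{0,t}0$. Let $\tilde u$ be the solution started from zero when $W$ is restricted to the spatial interval $O:=[-(1+\log T)L,(1+\log T)L]$. Then for all $r\ge2$ and all large $T$,
\begin{equation}\label{moments}
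\sup_{t\le T,\,x\in\R}\big(\|u(t,x)\|_{L^r}+\|\tilde u(t,x)\|_{L^r}\big)\le C_r\la(T),\qquad \sup_{(t,x)\in D(0,0)}\E|u(t,x)-\tilde u(t,x)|\le1.
\end{equation}
\end{Lemma}

\begin{proof}
For either field, the supremum $m$ of the $L^r$-norms is finite. By the Burkholder--Davis--Gundy inequality, $m\le C_rT^{1/4}(1+m)^\ga$. This gives the first bound.

Let $0=t_0<\dots<t_n=t\le T$ be a partition with steps of length at most $1$ and $n\le T+1$, and let $d(y)$ be the distance from $y$ to $\R\setminus O$. For $r\in[t_j,t_{j+1}]$, the function $e(r,y):=\E[(S_{t_j,r}\tilde u(t_j)(y)-\tilde u(r,y))^2]$ satisfies
\[ e(r,y)\le C\int_{t_j}^r\int_\R p_{r-r'}(y-\xi)^2\big(e(r',\xi)+\la(T)^2\one_{\{\xi\notin O\}}\big)\,\dd\xi\,\dd r'. \]
Since $d$ is bounded and $1$-Lipschitz, Gronwall's lemma for $\sup_y\ee^{2d(y)}e(r,y)$ gives $e(r,y)\le C\la(T)^2\ee^{-2d(y)}$. Now write
\[ u(t)-\tilde u(t)=\sum_{j=0}^{n-1}\big(S_{t_{j+1},t}S_{t_j,t_{j+1}}\tilde u(t_j)-S_{t_{j+1},t}\tilde u(t_{j+1})\big) \]
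and apply Lemma~\ref{L1}(1) to each term. For $|x|\le L$ we have $d(x)\ge L\log T$, so
\[ \E|u(t,x)-\tilde u(t,x)|\le CT\la(T)\sup_{r\le T}P_r\ee^{-d}(x)\le CT\la(T)\big(\ee^{-(L\log T)/2}+\ee^{-(\log T)^2/8}\big). \]
The right-hand side tends to $0$.
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\noindent\textbf{Proof of Theorem~\ref{main2}.}\quad
The field $X:=Y-Y'$ is controlled by $(H,1)$, where $H:=\si(Y)-\si(Y')$, and it belongs to $\B^\theta$ for some $\theta\in(0,1)$. By Lemma~\ref{dilute} and \eqref{select}, for every $\eta>0$ there are times $s=s(T)$ such that $\P(\Theta_s(0)>T^{2\eta})\to0$ as $T\to\infty$. Lemma~\ref{energy}(1) with $z=T^{\eta/2}$ then shows that, with probability tending to one,
\[ \av{H^2}{D(s,0)}\le T^{6\eta-1/2}. \]
Take $\eta<1/12$. By stationarity, $\E[H(0,0)^2\wedge1]=\E\av{H^2\wedge1}{D(s,0)}\to0$. Hence $H\equiv0$ by continuity.

It follows that $X(t)=P_{t-s}X(s)$ for all $s<t$. By \eqref{phi}, $|\partial_xX(s+T,0)|\le CL^{-1}\Theta_s(0)$, which tends to $0$ in probability. By stationarity, $\partial_xX\equiv0$. So $X$ is constant in space, and therefore also in time. For the last assertion, let $Y'$ be identically equal to a zero of $\si$.\hfill$\Box$

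\bigskip
\noindent\textbf{Proof of Theorem~\ref{main1}.}\quad
a) Take the fields of Lemma~\ref{barrier} for some $K$ and $a$. By part (2) of that lemma and (F2), $S_{s,t}\ov Y(s)$ decreases as $s\downarrow-\infty$ and lies between $\un Y(t)$ and $\ov Y(t)$. Let $Y(t)$ be its limit. The convergence takes place in $\cE$ by dominated convergence, so $Y$ is a solution by Lemma~\ref{L1}(1). It is covariant, and Lemma~\ref{barrier}(3) gives the bounds in (1). In the same way, $S_{s,t}\un Y(s)$ increases to a stable covariant solution.

b) Let $Y'$ be any stable stationary solution. It is jointly stationary with $W$, and hence with $Y$. By Theorem~\ref{main2}, $\zeta:=Y'-Y$ is a random constant, and $\si(y+\zeta)=\si(y)$ for all $y$ in the range of $Y$. This range is an interval. Since $|\si(y)|\to\infty$ as $|y|\to\infty$, the function $\si$ is not periodic on any half-line. So $\zeta=0$ whenever the range of $Y$ is unbounded.

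To see that this is a.s.\ the case, fix $m>0$ and let $G_s:=\{\sup_{t\le s,\,x\in\R}|Y(t,x)|\le m\}$. These events decrease in $s$ and all have the same probability. So they a.s.\ coincide with $G:=\{\sup|Y|\le m\}$, which therefore belongs to $\F_0$. As $S_{0,t}0$ is independent of $\F_0$, Lemma~\ref{L1}(1) gives $v(t)\P(G)\le2m$ for all $t$. By Lemma~\ref{L1}(3), $\P(G)=0$. This proves (2). In particular, all limits found in a) equal $Y$, whatever $K$ and $a$ are.

c) Let $|f|\le K$, and use the fields belonging to $K$. Then
\[ S_{0,t}f\le S_{0,t}\ov Y(0)+R(t)\le\ov Y(t)+R(t),\qquad R(t):=(S_{0,t}f-S_{0,t}\ov Y(0))^+. \]
Since $\ov Y\ge Z$, Lemma~\ref{L1}(1) gives $\E R(t,x)\le\E|Z(0,0)-K|$. The fields belonging to $-K$ provide a symmetric lower bound. Together with Lemma~\ref{barrier}(3), this proves the claimed membership in $\B^p$. Moreover, $S_{0,t}\ov Y(0)(x)-Y(t,x)$ has the law of $S_{-t,0}\ov Y(-t)(0)-Y(0,0)$, which tends to $0$. Thus,
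\[ \limsup_{t\to\infty}\sup_{x\in\R}\P\big(S_{0,t}f(x)-Y(t,x)>\delta\big)\le2\delta^{-1}\E|Z(0,0)-K|. \]
The right-hand side vanishes as $a\to\infty$. The lower deviation is treated in the same way, and (3) follows.\hfill$\Box$

\bigskip
\noindent\textbf{Proof of Theorem~\ref{main3}.}\quad
If $\sup_{t\ge1,\,x\in\R}\E|Y(t,x)|<\infty$, then $v$ is bounded by Lemma~\ref{L1}(1), which contradicts Lemma~\ref{L1}(3). This settles all $p\ge1$, and with them the case $\ga=1$. So let $\ga<1$. We will show that a bounded moment of $Y$ limits the growth of $V$, while stability forces $V$ to grow almost linearly. Throughout, $T$ is large, $V$ stands for $V(T)$, and $\Theta$ is formed with $X=Y$.

a) We first compare $Y$ with solutions started from zero. By Lemma~\ref{L1}, $V(9T)\le9V$ and $V\ge cT^{1/4}$. So Lemma~\ref{dilute} provides $\kappa\in(0,1/20)$ and $J\ge1$ such that
\begin{equation}\label{small}
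\P(\ov\Theta_s(x)>T^{-4\kappa}V)\le T^{-\kappa},\qquad s\ge JT,\quad x\in\R.
\end{equation}
Call a point $(t,x)$ with $t\ge JT$ \emph{regular} if the event $G:=\{\Theta_t(x)\le T^{-3\kappa}V\}$ has probability at least $3/4$. By \eqref{select}, for every $x$, every interval of length $T$ in $[JT,\infty)$ contains a time $t$ such that $(t,x)$ is regular.

Fix a regular point and put $D:=D(t,x)$. Let $u$ and $\tilde u$ be the fields of Lemma~\ref{local}, translated by $(t,x)$. Both are independent of $\F_t$. Let $M(r):=Y(r)-P_{r-t}Y(t)$ for $r\ge t$. By Lemma~\ref{L1}(1) and \eqref{phi}, both $\av{|Y-u|}{D}$ and $\av{|Y-M|}{D}$ have $\F_t$-conditional mean at most $C\Theta_t(x)$. Together with \eqref{moments} and $T^{-3\kappa}V\ge1$, this gives
\begin{equation}\label{couple}
\E\big[\one_G\big(\av{|Y-u|}{D}+\av{|Y-\tilde u|}{D}+\av{|M-\tilde u|}{D}\big)\big]\le CT^{-3\kappa}V.
\end{equation}

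b) Suppose that $\sup_{t\ge1,\,x\in\R}\E|Y(t,x)|^p<\infty$ for some $p\in(0,1)$. Let $\eta>0$ and $\Lambda:=T^\eta\la(T)$. By Lemma~\ref{L1}(3) and \eqref{moments} with large $r$, we have $\E\av{|u|\wedge\Lambda}{D}\ge V/8-1$. So by \eqref{couple},
\[ \tfrac34(V/8-1)\le\E\av{|Y|\wedge\Lambda}{D}+CT^{-3\kappa}V\le C\Lambda^{1-p}+CT^{-3\kappa}V. \]
As $\eta$ is arbitrary, we conclude that
\begin{equation}\label{upper} \limsup_{T\to\infty}\frac{\log V(T)}{\log T}\le\frac{1-p}{4(1-\ga)}. \end{equation}

c) Next we show that the mean of $\zeta:=\av{|\tilde u|}{D}$ is carried by a rare event. The law of $\zeta$ does not depend on $(t,x)$. By Lemma~\ref{L1}(3) and \eqref{moments}, $\E\zeta\ge V/9$ and $\E\zeta^2\le T^{C}$. On the other hand, $\zeta$ is independent of $G$ and satisfies $\zeta\le\ee\,\ov\Theta_t(x)+\av{|Y-\tilde u|}{D}$. So \eqref{small} and \eqref{couple} imply
\[ \P(\zeta>T^{-2\kappa}V)\le CT^{-\kappa}. \]
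In the formula $\E\zeta=\int_0^\infty\P(\zeta>\ell)\,\dd\ell$, the range $\ell<T^{-2\kappa}V$ contributes at most $T^{-2\kappa}V$, and the range $\ell>T^C$ at most $1$. Hence there is a level $\ell\ge T^{-2\kappa}V$ such that $q:=\P(\zeta>\ell)$ satisfies
\begin{equation}\label{level} q\,\ell\ge\frac{cV}{\log T},\qquad q\le CT^{-\kappa}. \end{equation}

d) We now add up these rare events over many boxes. Let $n:=\lfloor T^{\kappa/2}\rfloor$, $\hat T:=nT$ and $\hat L:=\sqrt n\,L$. By a), applied on the scale $\hat T$, there is $s\ge J\hat T$ such that
\[ \hat G:=\{(\phi_{\hat L}\ast|Y(s)|)(0)\le V(\hat T)\} \]
has probability at least $3/4$. The set $[s,s+2\hat T]\times[-\hat L,\hat L]$ contains $N$ non-overlapping rectangles of duration $2T$ and width $2(1+\log T)L$, where
\[ cn^{3/2}/\log T\le N\le n^{3/2}. \]
In the $i$th rectangle, choose a regular point $(t_i,x_i)$, with $x_i$ the spatial midpoint and $t_i$ in the first half of its time interval. Let $D_i$, $G_i$, $\tilde u_i$, $M_i$ and $\zeta_i$ be the corresponding objects from a) and c). The variable $\zeta_i$ depends only on the noise in the $i$th rectangle, so the $\zeta_i$ are independent. Define
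\[ E_i:=\hat G\cap G_i\cap\{\zeta_i>\ell\}\cap\{\av{|M_i-\tilde u_i|}{D_i}\le\ell/2\}. \]
The event $\hat G\cap G_i$ has probability at least $1/2$ and is independent of $\zeta_i$. By \eqref{couple} and \eqref{level},
\[ \P(E_i)\ge q/2-CT^{-3\kappa}V/\ell\ge q/4. \]
Furthermore, $\P(E_i\cap E_j)\le q^2$ for $i\ne j$, and $Nq\le CT^{-\kappa/4}\to0$. Bonferroni's inequality yields
\begin{equation}\label{union} \P\Big(\bigcup_iE_i\Big)\ge Nq/8. \end{equation}

On $E_i$ we have $\av{|M_i|}{D_i}\ge\ell/2$, and hence $\iint_{D_i}M_i^2\ge\ell^2L^3/2$. Apply Lemma~\ref{energy}(2) on the scale $\hat T$, to the set $\bigcup_iD_i$, with $\tau=t_i$ on $D_i$ and $h=T$. On $\hat G$ we have $\Xi\le10V(\hat T)$. Choosing $z=c\,\ell/(\sqrt n\,V(\hat T))$ with a small constant $c$, we obtain
\[ \P\Big(\bigcup_iE_i\Big)\le\frac{C\sqrt n\,V(\hat T)}{\ell}. \]
Comparing this with \eqref{union} and using \eqref{level}, we arrive at
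\begin{equation}\label{super} V(nT)\ge\frac{cNq\ell}{\sqrt n}\ge\frac{c\,n\,V(T)}{\log^2T}. \end{equation}

e) Iterate \eqref{super} along $T_{j+1}:=\lfloor T_j^{\kappa/2}\rfloor T_j$, starting from a large $T_0$. Since $\log T_j$ grows geometrically and $\log\log T_j\le Cj$ for $j\geq1$, we get $\log(V(T_j)/T_j)\ge-Cj^2$. Hence $\log V(T_j)/\log T_j$ has lower limit at least $1$. By \eqref{upper}, every $p\in(0,1)$ with $\sup_{t\ge1,\,x\in\R}\E|Y(t,x)|^p<\infty$ therefore satisfies $1-p\ge4(1-\ga)$, that is, $p\le4\ga-3$. By \eqref{pointwise}, at least one such $p$ exists, so $\ga>3/4$.\hfill$\Box$

\end{document}
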